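# The circumference of sparse random graphs and of the percolated hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $c>0$ the longest cycle of $G(n,c/n)$ has length $(f(c)+o(1))n$, where $f$ is a continuous function given by a variational formula. In the supercritical phase, the existence of the limit was known only for $c\ge 20$. The same limit holds for percolation on the hypercube, on the middle layer graph, and on all regular graphs of growing degree that satisfy two isoperimetric conditions. We also determine the constant at the phase transition: if $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, then the longest cycle of $G(n,(1+\varepsilon)/n)$ has length $\big(\tfrac34+\tfrac{\pi}{2\sqrt3}+o(1)\big)\varepsilon^2n$.

## 1. Introduction

Write $L(\Gamma)$ for the length of a longest cycle of a graph $\Gamma$. Write $G_p$ for the subgraph of $G$ that keeps each edge independently with probability $p$. "Whp" means with probability tending to 1.

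### Previous results

**Random graphs.** Ajtai, Komlós and Szemerédi [1] proved that $L(G(n,c/n))=\Theta(n)$ whp for $c>1$. Anastos and Frieze [8] proved that $L(G(n,c/n))/n$ converges when $c$ is large, and Anastos [5] extended this to $c\ge20$. The range $1<c<20$ remained open.

**The phase transition.** For $p=(1+\varepsilon)/n$ with $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, Łuczak [17] showed that $L/(\varepsilon^2n)$ lies asymptotically between $4/3$ and $2$. The best known bounds were $1.581$ (Anastos [4]) and $1.7395$ (Kemkes and Wormald [15]). Finding the constant is Open Question 5.1.3 in Krivelevich's recent notes [16].

**The hypercube.** Anastos, Diskin, Erde, Kang, Krivelevich and Lichev [7] proved that $L(Q^d_{c/d})\ge(1-o_c(1))2^d$ as $c\to\infty$, with an error polynomially small in $c$. They conjectured an exponentially small error, and asked whether their theorem holds for the middle layer graph. Anastos [6] proved that $L(Q^d_{(1+\varepsilon)/d})=\Theta(\varepsilon^22^d)$ for small constant $\varepsilon>0$. The asymptotic value of $L(Q^d_{c/d})$ was not known for any constant $c>1$. For general regular graphs, under isoperimetric assumptions related to ours, Diskin, Kang, Krivelevich and Markbreit [12] obtained cycles of length $\Omega(n/(d\log d))$.

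### New results

Call a sequence of $d$-regular graphs $G$ on $n$ vertices **admissible** if there are $M\to\infty$ and $0<\kappa\to0$, with $\log M=o(d)$, such that:

* **(H1)** for each fixed $\xi>0$ and all large $n$, $e(S,V\setminus S)\ge dn/M$ whenever $\xi n\le|S|\le(1-\xi)n$;
* **(H2)** $e(S)\le\kappa d|S|$ whenever $|S|\le M^{15}$.

These conditions imply $d\to\infty$ and $n>M^{15}$. The following sequences are admissible.

* Complete graphs, and more generally all regular graphs with $d\to\infty$ and $e(S,V\setminus S)\ge d^{19/20}|S|$ for $|S|\le n/2$. Take $M=d^{1/16}$ and use $e(S)\le|S|^2$.
* The hypercube $Q^d$. Take $M=d^2$ and use Harper's inequality $e(S)\le\frac12|S|\log_2|S|$.
* The graph induced by the two middle layers of $Q^{2d-1}$. Take $M=d^2$. Its second eigenvalue is $d-1$, which gives (H1), and Harper's inequality gives (H2).

A **local rule** $\theta$ assigns a number $\theta(v,u)=-\theta(u,v)$ to each oriented edge of each locally finite graph. It must be bounded and, for some fixed $r$, depend only on the isomorphism type of the $r$-neighbourhood of the oriented edge. Let $T_c$ be the Poisson$(c)$ Galton–Watson tree with root $o$, and define

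$$f(c)=\inf_{\theta}\ \mathbb E\,\max\Big(\{0\}\cup\{1+\theta(o,u)+\theta(o,u'):\ u\ne u'\text{ are neighbours of }o\text{ in }T_c\}\Big),$$

where the infimum is over local rules. Clearly $0\le f\le1$.

**Theorem 1.** *The function $f$ is continuous and nondecreasing, and vanishes on $(0,1]$. For every admissible sequence $G$ and every $c>0$, if $pd\to c$ then*
$$L(G_p)/n\to f(c)\quad\text{in probability.}$$
*In particular, $L(G(n,c/n))/n$ and $L(Q^d_{c/d})/2^d$ converge for every $c$, and their limits are equal.*

**Theorem 2.** *Let*
$$\gamma=\frac34+\frac{\pi}{2\sqrt3}=1.6568\ldots$$
*If $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, then $L(G(n,(1+\varepsilon)/n))/(\varepsilon^2n)\to\gamma$ in probability.*

**Corollary 3.** *We have $f(1+\varepsilon)=(\gamma+o(1))\varepsilon^2$ as $\varepsilon\downarrow0$, and $1-f(c)=(1+o(1))ce^{-c}$ as $c\to\infty$.*

The first statement follows from Theorems 1 and 2 by letting $\varepsilon\to0$ slowly. The second follows from Theorem 1 and Frieze's corresponding estimate for $G(n,c/n)$ [14].

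So the $\Theta(\varepsilon^2)$ in [6] is $(\gamma+o_\varepsilon(1))\varepsilon^2$, the middle layer question of [7] has a positive answer, and the exponential-error conjecture of [7] holds for constant $pd$. We do not treat the hypercube when $pd$ tends to $1$ or to $\infty$ at a prescribed rate.

### Method

We compare $L$ with a linear program. Its penalised version can be solved by a local algorithm and rounded to a family of long paths (Section 2). A tapering argument shows that the penalty can be removed, even after any small set of edges is deleted (Section 3). This gives the continuity of $f$. It also lets us set aside the large clusters of a barely supercritical subpercolation, which we use to join the paths (Section 4). For Theorem 2 we solve the program exactly on the cubic tree with exponential weights (Sections 5 and 6).

Joining paths by sprinkling follows the strategy of [4, 6, 7]. The locality of the program is analogous to that of the matching number [13]. Section 5 follows the approach of Aldous [3] to the assignment problem. Long cycles were studied non-rigorously by the cavity method in [18].

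## 2. A linear program

Let $\Gamma$ be a finite simple graph with edge weights $w_e\ge0$. Let $\Sigma_v$ be the family of sets of zero or two edges at $v$, and let $\Pi_v$ be the convex hull of their indicator vectors. We will use that

$$z\ge0,\qquad \sum_e z_e\le2,\qquad z_e\le\sum_{e'\ne e}z_{e'}\ \text{ for all }e\qquad\Longrightarrow\qquad z\in\Pi_v. \tag{1}$$

Indeed, if $\sum z_e=2y>0$, then $z/y$ has entries in $[0,1]$ with sum 2, so it is a convex combination of indicators of pairs.

A **state** is a family $x=(x_v)$ with $x_v\in\Pi_v$. It is **consistent** if $x_u(uv)=x_v(uv)$ for every edge $uv$. For $\lambda>0$ put

$$J_\lambda(x)=\sum_{e=uv}\Big(w_e\,\frac{x_u(e)+x_v(e)}2-\lambda\,|x_u(e)-x_v(e)|\Big).$$

Let $\Psi_\lambda(\Gamma)$ be the maximum of $J_\lambda$ over all states, and let $\Psi(\Gamma)$ be its maximum over consistent states. The latter does not depend on $\lambda$ and is monotone under adding edges.

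For an antisymmetric function $\theta$ on oriented edges, put

$$h_\theta(v)=\max_{\sigma\in\Sigma_v}\sum_{vu\in\sigma}\Big(\frac{w_{vu}}2+\theta(v,u)\Big),\qquad D(\theta)=\sum_vh_\theta(v).$$

Every cycle $C$ gives a consistent state. By the minimax theorem,

$$w(C)\le\Psi(\Gamma)\le\Psi_\lambda(\Gamma)=\min_{\|\theta\|_\infty\le\lambda}D(\theta). \tag{2}$$

With unit weights, $f(c)=\inf_\theta\mathbb E\,h_\theta(o)$.

Let $\nu(\Gamma)$ be the maximum number of edge-disjoint cycles in $\Gamma$.

**Lemma 4 (rounding).** *If all weights are at most $\lambda$, then for some $k$ there is a union $H$ of $k$ vertex-disjoint paths in $\Gamma$ with*
$$w(H)-\lambda k\ge\Psi_\lambda(\Gamma)-3\lambda\nu(\Gamma).$$

*Proof.* Prescribing a weak sign for each difference $x_u(uv)-x_v(uv)$ defines a polytope of states on which $J_\lambda$ is linear. So $J_\lambda$ is maximised at an extreme point $x$ of one such polytope.

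Let $\Phi_v$ be the smallest face of $\Pi_v$ containing $x_v$, and let $k_v$ be its dimension. Let $j_v$ be the number of non-integral coordinates of $x_v$. These are exactly the coordinates that are not constant on $\Phi_v$. Let $F$ be the set of edges $e=uv$ with $x_u(e)=x_v(e)\in(0,1)$. Then $\sum k_v\le|F|$. Otherwise we could move $x$ in two opposite directions within $\prod\Phi_v$ while preserving the equalities on $F$, contradicting extremality.

Adjacent vertices of $\Pi_v$ differ in exactly two coordinates, since two disjoint pairs $\{a,b\},\{a',b'\}$ have the same midpoint as $\{a,a'\},\{b,b'\}$. The direction space of $\Phi_v$ has a basis of edge directions, so $j_v\le2k_v$. Hence

$$2|F|\le\sum j_v\le2\sum k_v\le2|F|,$$

and equality holds throughout. Thus every non-integral coordinate belongs to an edge of $F$, and the $k_v$ basis directions are supported on disjoint pairs of coordinates. Every edge of $\Phi_v$ is parallel to one of them, and all $k_v$ directions occur at each vertex of $\Phi_v$. So $\Phi_v$ is a product of $k_v$ segments. On each segment, the two coordinates are $(t,t)$ or $(t,1-t)$ with $0\le t\le1$.

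These pairs link the edges of $F$ into edge-disjoint closed trails, of which there are at most $\nu=\nu(\Gamma)$. In each trail, drop the equality at one edge and keep the others. This leaves one free parameter $t\in[0,1]$, on which the weight part of $J_\lambda$ depends affinely. Move $t$ to the better endpoint. The penalty increases by at most $\lambda$ per trail. We obtain an integral state $x'$ with $J_\lambda(x')\ge\Psi_\lambda-\lambda\nu$.

Let $H_0$ consist of the edges chosen in $x'$ by both endpoints, and let $b$ count the edges chosen by exactly one. Then $J_\lambda(x')\le w(H_0)-\lambda b/2$. The graph $H_0$ has maximum degree at most 2 and at most $b$ vertices of degree 1. So it consists of at most $b/2$ paths and at most $\nu$ cycles. Deleting one edge from each cycle proves the lemma. ∎

Until the end of Section 4, all weights equal 1.

**Lemma 5 (locality).** *For all $\lambda,\beta>0$ there is a local rule $\theta$ such that $D(\theta)\le\Psi_\lambda(\Gamma)+\beta e(\Gamma)$ for every finite graph $\Gamma$.*

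*Proof.* We run the projected subgradient method on the convex function $D$, which has one variable per edge. Start from $\theta_0=0$. Given $\theta_i$, let $x_v$ be the average of the indicators of all maximisers in $h_{\theta_i}(v)$. Then $g_i(v,u)=x_v(vu)-x_u(vu)\in[-1,1]$ is a subgradient of $D$ at $\theta_i$. Let $\theta_{i+1}$ be $\theta_i-\beta g_i$, truncated to $[-\lambda,\lambda]$. By induction, every $\theta_i$ is a local rule.

For a minimiser $\theta^*$ in (2),
$$\|\theta_{i+1}-\theta^*\|_2^2\le\|\theta_i-\theta^*\|_2^2-2\beta\big(D(\theta_i)-\Psi_\lambda\big)+\beta^2e(\Gamma).$$
Sum over $0\le i<T=\lceil\lambda^2/\beta^2\rceil$ and use $\|\theta^*\|_2^2\le\lambda^2e(\Gamma)$. By convexity, $\theta=T^{-1}\sum_{i<T}\theta_i$ works. ∎

## 3. Stability and continuity

In this section $G$ is any sequence of $d$-regular graphs with $d\to\infty$, and $\Gamma=G_p$ with $pd\to c$.

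Explore balls of fixed radius in $\Gamma$ around two distinct vertices. The number of vertices found is bounded in probability, and any given edge between them is present with probability $O(1/d)$. So the two balls converge jointly to balls in independent copies of $T_c$. By the second moment method, every bounded function $g$ of a rooted ball of fixed radius satisfies

$$\frac1n\sum_vg(\Gamma,v)\to\mathbb E\,g(T_c,o)\quad\text{in probability.} \tag{3}$$

The degrees have bounded moments of every order. Together with (3), this gives $\sum_v\deg_\Gamma(v)^3\le Cn$ whp for some $C=C(c)$. In particular, by Cauchy–Schwarz, any vertex set $U$ has total degree at most $\sqrt{Cn|U|}$. For fixed $r$, only $o(n)$ vertices lie on cycles of length at most $r$, so $\nu(\Gamma)=o(n)$ whp.

Applying (3) to $h_\theta$, and using (2) and Lemma 5, we find that for all fixed $\lambda,\beta>0$, whp

$$L(\Gamma)\le\Psi(\Gamma)\le(f(c)+\beta)n\qquad\text{and}\qquad\Psi_\lambda(\Gamma)\ge(f(c)-\beta)n. \tag{4}$$

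This proves the upper bound in Theorem 1.

Let $B(\Gamma)$ be the set of vertices of degree at least 3 in the 2-core of $\Gamma$. Let $B_r(\Gamma)$ be the set of vertices at which at least three edges each start a non-backtracking walk of length $r$.

**Lemma 6.** *For every $n$-vertex graph $\Gamma$ and every edge set $F$,*
$$|B(\Gamma)\setminus B(\Gamma-F)|\le2|F|\qquad\text{and}\qquad|B_r(\Gamma)\setminus B(\Gamma)|\le n/r.$$

*Proof.* The sum $\sum_v(\deg_{\rm core}(v)-2)_+$ equals $2(e(\text{core})-|V(\text{core})|)$. Deleting $F$ from the core lowers the latter quantity by at most $2|F|$. Subsequently deleting vertices of degree at most 1 does not lower it. No summand increases, and the summand of each vertex that leaves $B$ decreases. This proves the first bound.

The edges outside the 2-core form a forest in which each tree has at most one core vertex. Root each tree at that vertex, or arbitrarily if there is none. Partition the non-core vertices into downward paths by joining each of them to one child of greatest height, if it has a child.

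A core vertex of $B_r\setminus B$ has at least one child edge that starts a downward path of length $r$. A non-core vertex of $B_r$ has at least two. In both cases the vertex has a child that is the top of a path of our partition with at least $r$ vertices. There are at most $n/r$ such paths. ∎

**Proposition 7 (stability).** *For all $c,\beta>0$ there is $\eta>0$ such that whp $\Psi(\Gamma-F)\ge(f(c)-\beta)n$ for every set $F$ of at most $\eta n$ edges.*

*Proof.* We may assume $\beta<1/2$, and it suffices to prove the bound with $5\beta$ in place of $\beta$.

If $T_c$ survives, its vertices with infinitely many descendants form a leafless Galton–Watson tree in which the probability of exactly one child is less than 1. So almost surely every infinite ray from $o$ contains a vertex with at least three infinite branches. By König's lemma there is $\ell$ such that, with probability greater than $1-\beta$, every $\ell$-vertex path starting at $o$ contains such a vertex.

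Call $v\in V(\Gamma)$ *$r$-bare* if some $\ell$-vertex path starting at $v$ avoids $B_r(\Gamma)$. By (3), for each fixed $r$, whp at most $\beta n$ vertices are $r$-bare.

Let $\Delta$ be a large integer, and put $m=\lceil\Delta/\beta\rceil$, $\lambda=r=\Delta^2$ and $\eta=\Delta^{-2}$. Implicit constants below depend only on $c$. By (4) and Lemma 4, whp $\Gamma$ contains a union $H$ of $k$ disjoint paths with $e(H)-\lambda k\ge(f(c)-2\beta)n$. In particular $k\le2n/\Delta^2$. The rest of the proof is deterministic.

Given $F$, let $F'$ consist of $F$ and all edges at vertices of degree greater than $\Delta$. The bound on $\sum\deg^3$ gives $|F'|=O(n/\Delta^2)$. Put $\Gamma'=\Gamma-F'$, $B'=B(\Gamma')$ and $H'=H-F'$. Then $H'$ consists of $O(n/\Delta^2)$ paths, and Lemma 6 gives $|B_r(\Gamma)\setminus B'|=O(n/\Delta^2)$.

For an edge $e$ on a path of $H'$, let $j(e)$ be the minimum of three numbers: $m$, the number of vertices of $B'$ on the path to the left of $e$, and the number to the right. Put $j(e)=0$ for all other edges. If $j(e)>0$, then $e$ lies on a path between two vertices of the 2-core of $\Gamma'$, so $e$ belongs to this 2-core.

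*Most edges of $H$ have $j(e)=m$.* Cut each path of $H'$ into blocks of $2\ell$ consecutive vertices and a shorter remainder. Call a block good if it meets $B'$. A block that is not good either consists of $r$-bare vertices or meets $B_r(\Gamma)\setminus B'$. If the left endpoint of $e$ lies in a good block other than the first $m$ and the last $m$ good blocks of its path, then $j(e)=m$. So the number of edges of $H$ with $j(e)<m$ is at most $\beta n+O(\ell mn/\Delta^2)$. For large $\Delta$ this is at most $2\beta n$.

*Tapering.* Define
$$z_e=\frac{j(e)+1}{m+\Delta}\quad\text{if $e$ is in the 2-core of }\Gamma',\qquad z_e=0\quad\text{otherwise.}$$
We check (1) at each core vertex $v$. The sum of $z$ at $v$ is at most $(2m+\Delta)/(m+\Delta)\le2$. For the remaining condition there are two cases.

* If $v\in B'$, the two largest values of $j$ on the core edges at $v$ differ by at most 1. A third core edge makes up this difference.
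* If $v\notin B'$, then $j$ does not change when a path passes through $v$, and it vanishes at $v$ if a path ends there. So the two core edges at $v$ have equal values of $z$.

Thus $z$ defines a consistent state, and
$$\Psi(\Gamma-F)\ge\Psi(\Gamma')\ge\frac m{m+\Delta}\,(f(c)-4\beta)n\ge(f(c)-5\beta)n.\qquad∎$$

**Corollary 8.** *For all $c,\beta>0$ there is $\eta>0$ such that the following holds whp for every fixed $K$. For every vertex set $U$ with $|U|\le\eta n$, the graph $\Gamma-U$ contains disjoint $K$-vertex paths covering at least $(f(c)-\beta)n$ vertices.*

*Proof.* The set $U$ meets at most $\sqrt{C\eta}\,n$ edges. Apply Proposition 7 with $\beta/2$, and then Lemma 4 to $\Gamma-U$ with $\lambda=K$. Cutting the resulting paths into $K$-vertex paths loses fewer than $K$ vertices from each. ∎

It is essential below that $\eta$ does not depend on $K$.

**Properties of $f$.** By (4) and Proposition 7, $\Psi(\Gamma)/n\to f(c)$ in probability, so $f$ is nondecreasing. It is an infimum of continuous functions of $c$, so it is upper semicontinuous and hence right-continuous. Under the usual coupling, whp $G_{(c-\delta)/d}$ is obtained from $G_{c/d}$ by deleting at most $\delta n$ edges. So Proposition 7 gives left-continuity.

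Finally, a consistent state is supported on the 2-core, so $\Psi$ is at most the order of the 2-core. For $c\le1$ this order is $o(n)$ by (3), because $T_c$ is finite. Thus $f(c)=0$ for $c\le1$.

## 4. Joining the paths

Now let $G$ be admissible. Write $d_X(v)$ for the number of $G$-neighbours of $v$ in $X$.

We use two kinds of sprinkling, each with a constant intensity $\zeta\le1/2$.

* An **edge layer** is a copy of $G_{\zeta/d}$.
* In an **arrow layer**, each vertex $v$ is *active* with probability $\zeta$. Each active $v$ is joined to a uniformly random $G$-neighbour $\pi(v)$. All choices are independent.

An arrow layer can be coupled inside $G_{4\zeta/d}$. To see this, open each oriented edge with probability $1-(1-\zeta)^{1/d}\le2\zeta/d$, and let each vertex choose a uniformly random open outgoing edge if it has one.

The next lemma is a variant of the depth-first search argument of [9].

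**Lemma 9.** *Let $m\ge4h\ge4$. Suppose we are given a set of "links", each going from one element of $[m]$ to another and carrying a possibly empty set called its support. Suppose that for all disjoint $h$-sets $I,J\subseteq[m]$ and every union $W$ of at most $m$ supports, some link from $I$ to $J$ has support disjoint from $W$. Then there is a directed cycle through at least $m-4h$ elements whose links have pairwise disjoint supports.*

*Proof.* Run depth-first search on $[m]$, following only links whose supports avoid the union $W$ of all supports used so far. At some moment the numbers of finished and unvisited elements are equal. At that moment no link from a finished element to an unvisited one avoids $W$. So both numbers are less than $h$, and the stack is a directed path on more than $m-2h$ elements. Close it by a link avoiding $W$ from its last $h$ elements to its first $h$. ∎

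### 4.1 A reservoir

The following is a robust form of the sprinkling argument of [2].

**Lemma 10.** *Fix $c_1>1$. Let $\Gamma_1=G_{c_1/d}$, and let $R$ be the set of vertices in its components of order at least $M^3$. There are a constant $\rho>0$ and a random set $R_0\subseteq R$ such that, for each fixed $\xi>0$, whp:*

* **(R1)** *all but $o(n/M)$ vertices $v$ have $d_{R_0}(v)\ge\rho d$;*
* **(R2)** *for all $A,B\subseteq R_0$ of size at least $\xi n$ and all $W\subseteq V$ with $|W|\le n/M^6$, there is an $A$–$B$ path in $\Gamma_1[R]-W$.*

*Proof.* Choose $\zeta\in(0,1/2]$ with $1+6\zeta\le c_1$. Couple inside $\Gamma_1$ three independent objects: $\Gamma_0=G_{(1+\zeta)/d}$, an arrow layer and an edge layer. Let $R_0$ be the set of vertices in components of $\Gamma_0$ of order at least $M^3$.

*(R1).* Fix a set $U$ of $q\le M$ vertices. Explore the components of $\Gamma_0$ that meet $U$ by querying edges from the reached set to its complement. If $U\cap R_0=\emptyset$, the final set has some size $t\in[q,qM^3]$. By (H2), at least $(1-2\kappa)dt$ edges were queried, and fewer than $t$ answers were positive. Chernoff's bound, summed over $t\ge q$, gives
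$$\mathbb P(U\cap R_0=\emptyset)=O(e^{-bq})$$
for a constant $b=b(\zeta)>0$.

Take $q=\lceil4b^{-1}\log M\rceil\le d/2$, and choose $\rho>0$ with $1-2\rho\ge e^{-b/2}$. If $d_{R_0}(v)<\rho d$, then a random $q$-set of neighbours of $v$ misses $R_0$ with probability at least $(1-2\rho)^q$. Hence
$$\mathbb P(d_{R_0}(v)<\rho d)=O(e^{-bq/2})=O(M^{-2}),$$
and Markov's inequality gives (R1).

*(R2).* Condition on a graph $\Gamma_0$ that satisfies (R1) and the degree bound of Section 3. Suppose (R2) fails. Then for some $W$ there is a partition $R_0\setminus W=X\cup Y$ with $|X|,|Y|\ge\xi n/2$ and no $X$–$Y$ path in $\Gamma_1-W$. Both parts are unions of components of $\Gamma_0[R_0]-W$. The number of these components is at most $n/M^3+\sqrt{Cn|W|}=O(n/M^3)$. So there are at most $\exp(O(n/M^3))$ candidate triples $(W,X,Y)$. Fix one.

Put $\rho'=\min(\rho/3,\xi/4)$, and let
$$S=\{v:d_X(v)\ge\rho'd\},\qquad T=\{v:d_Y(v)\ge\rho'd\}.$$
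Double counting gives $|S|,|T|\ge\xi n/4$. A vertex outside $S\cup T$ is either exceptional in (R1) or has $d_W(v)\ge\rho d/3$. So there are $o(n/M)$ such vertices.

Choose $T_0\subseteq T$ of size $\lceil\xi n/8\rceil$ and apply (H1) to $S\setminus T_0$. After discarding $W$ and the vertices outside $S\cup T$, we obtain disjoint sets $S_1\subseteq S\setminus W$ and $T_1\subseteq T\setminus W$ with $e_G(S_1,T_1)\ge dn/(2M)$.

Call $v\in S_1$ *hooked* if it is active and $\pi(v)\in X$. Define hooked vertices of $T_1$ in the same way using $Y$. These events are independent, and each has probability at least $\zeta\rho'$. Each vertex affects at most $d$ edges. By McDiarmid's inequality, with probability $1-\exp(-\Omega(n/M^2))$ there are $\Omega(dn/M)$ edges of $G$ between hooked vertices of $S_1$ and hooked vertices of $T_1$.

With probability $1-\exp(-\Omega(n/M))$, the edge layer contains one of these edges. It then connects $X$ to $Y$ in $\Gamma_1-W$. A union bound over the triples completes the proof. ∎

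### 4.2 The lower bound in Theorem 1

We may assume $f(c)>0$, so $c>1$. Choose constants in the following order.

1. Choose $\beta<f(c)/20$ with $1/\beta$ an integer.
2. Using continuity, choose $c'\in(1,c)$ with $f(c')\ge f(c)-\beta$.
3. Choose $\eta\le\beta^2$ as in Corollary 8 for $c'$ and $\beta$.
4. Choose $c_1\in(1,c')$ such that $T_{c_1}$ survives with probability less than $\eta/2$.
5. Put $\zeta=\min(\eta/4,(c-c')/7)$ and $a=\zeta^2\beta^4/20$.
6. Let $K$ be a sufficiently large multiple of $\beta^{-2}$.

Couple inside $G_p$ four independent objects: $\Gamma=G_{c'/d}$, one arrow layer and two edge layers, all three of intensity $\zeta$. Inside $\Gamma$ take $\Gamma_1$, $R$ and $R_0$ as in Lemma 10. By (3), whp $|R|\le\eta n/2$.

**Step 1: short paths.** Reveal $\Gamma$, $\Gamma_1$, $R_0$ and the set $Z$ of active vertices, but not $\pi$. Whp $|Z|\le\eta n/2$. By Chebyshev's and Markov's inequalities, whp all but $o(n)$ vertices $v$ satisfy

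$$d_{Z\setminus R}(v)\ge\zeta\,d_{V\setminus R}(v)-d^{2/3}. \tag{5}$$

Corollary 8 gives disjoint $K$-vertex paths $P_1,\dots,P_N$ in $\Gamma-(R\cup Z)$ with $NK\ge(f(c)-2\beta)n$. The two **ends** of a path are the sets of its first and its last $\beta K$ vertices.

Now reveal $\pi$. Put $\omega=\min(\kappa^{-1/2},M)$, so that $\omega\to\infty$. Call $z\in Z$ *crowded* if $|\pi^{-1}(\pi(z))|>\omega$. The expected number of other vertices with the same image as $z$ is at most 1, so whp $o(n)$ vertices are crowded.

The **brush** of an end $E$ consists of $E$ and all uncrowded $z\in Z\setminus R$ with $\pi(z)\in E$. Brushes are pairwise disjoint, and each has at most $K\omega$ vertices.

**Claim.** *Whp the union of any $\beta n/K$ or more brushes spans at least $adn$ edges of $G$.*

*Proof.* Let $X$ be the union of the corresponding ends. Then $|X|\ge\beta^2n\ge2|R|$. By (5),
$$\sum_{z\in Z\setminus R}d_X(z)\ge\zeta d(|X|-|R|)-o(dn)\ge\zeta\beta^2dn/3.$$
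Consider the sum
$$\sum_{z\in Z\setminus R}d_X(z)\,\mathbf 1\{\pi(z)\in X\}.$$
Its terms are independent and lie in $[0,d]$. By Cauchy–Schwarz, its mean $\sum_z d_X(z)^2/d$ is at least $\zeta^2\beta^4dn/9$. By Hoeffding's inequality, the sum is at least $2adn$ with probability at least $1-e^{-b'n}$, where $b'>0$ does not depend on $K$.

There are at most $4^{n/K}$ choices of $X$, so a union bound applies for large $K$. Crowded vertices contribute $o(dn)$ to the sum, and the remaining terms count distinct edges inside the union of the brushes. ∎

**Step 2: long paths.** Put $s=\lceil M^{13}\rceil$. We run a depth-first search on $P_1,\dots,P_N$, querying the first edge layer. Each path on the stack has an entry end and an exit end.

* If the stack is empty, push an unvisited path and label its ends arbitrarily.
* Otherwise query, one at a time, the unqueried edges of $G$ from the exit brush of the top path to the brushes of unvisited paths. At the first positive answer, push the path reached, with the end reached as its entry. If no such edge remains, pop the top path and *discard* it.
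* Whenever the stack holds $s$ paths, output them as a *chain* and empty the stack.

In the end, every path is discarded or belongs to a chain. There are at most $N\le n/K$ positive answers. So by Chernoff's bound, whp there are at most $2dn/(\zeta K)$ queries.

We show that fewer than $\beta n/K$ paths are discarded. Consider an edge of $G$ between the exit brushes of discarded paths $P$ and $P'$, where $P$ was pushed no later than $P'$. If $P$ was discarded before $P'$ was pushed, then the edge was queried. Otherwise $P=P'$, or $P$ was on the stack when $P'$ was pushed.

To count the unqueried edges, split the paths into blocks of $s$ in the order in which they were pushed. Enlarge each block by the paths that were on the stack when the block began. For an unqueried edge, $P$ and $P'$ lie in a common enlarged block.

There are at most $2n/(sK)$ blocks. The exit brushes of an enlarged block contain at most $2sK\omega\le M^{15}$ vertices. By (H2), the number of unqueried edges is therefore at most
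$$\frac{2n}{sK}\cdot\kappa d\cdot2sK\omega=4\kappa\omega\,dn=o(dn).$$
So the exit brushes of the discarded paths span at most $2dn/(\zeta K)+o(dn)$ edges, which is less than $adn$ for large $K$. By the Claim, fewer than $\beta n/K$ paths are discarded.

Each chain yields a path of $G_p$ that contains the middle $(1-2\beta)K$ vertices of each of its members. Consecutive members are joined by an edge of the first edge layer and at most two arrows. After shortening, we obtain disjoint paths $Q_1,\dots,Q_m$ in $V\setminus R$, each with exactly $t=(1-2\beta)Ks$ vertices, such that
$$mt\ge(1-2\beta)(NK-\beta n)\ge(f(c)-5\beta)n.$$
Note that $M^{13}\le t=o(n)$.

**Step 3: one cycle.** The *head* and *tail* of $Q_i$ are its first and last $\beta t$ vertices. Put $h=\lceil\beta n/t\rceil$, so that $m\ge4h$.

Let $X$ be a union of $h$ heads or of $h$ tails. Then $|X|\ge\beta^2n$, and (R1) gives $e_G(X,R_0)\ge\rho\beta^2dn/2$. Each $v\in R_0$ has a neighbour in $X$ in the second edge layer with probability at least $\zeta d_X(v)/(2d)$, independently of the others. So with probability $1-e^{-\Omega(n)}$, at least $\xi n$ vertices of $R_0$ have such a neighbour, where $\xi=\zeta\rho\beta^2/8$. Since $m=o(n)$, whp this holds for all choices of $X$.

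Define a link from $i$ to $j$ to be a path of $G_p$ from the tail of $Q_i$ to the head of $Q_j$ whose interior lies in $R$ and has at most $2M^6$ vertices. Its support is its interior.

We check the hypothesis of Lemma 9. A union $W$ of at most $m$ supports has size at most $2n/M^7\le n/(2M^6)$. Given disjoint $h$-sets $I$ and $J$, let $A$ and $B$ be the neighbourhoods in $R_0$, in the second edge layer, of the tails indexed by $I$ and the heads indexed by $J$. By (R2) and Menger's theorem, $\Gamma_1[R]-W$ contains more than $n/(2M^6)$ disjoint $A$–$B$ paths. One of them has at most $2M^6$ vertices, and it gives the required link.

Lemma 9 now gives a cycle in $G_p$ of length at least
$$(m-4h)(1-2\beta)t\ge(f(c)-12\beta)n.$$
Since $\beta$ can be arbitrarily small, Theorem 1 follows. ∎

## 5. Exact solution on the cubic tree

Let $\mathbb T$ be the 3-regular tree, with independent mean-one exponential weights $W_e$. Put
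$$g(y,y')=\max(y,y')-(y+y')_+=\min\{\max(y,y'),\,-\min(y,y')\}.$$
Let $Y$ have the continuous distribution given, for $t\ge0$, by
$$\mathbb P(Y>t)=\varphi(t)=\frac{3e^t}{1+3e^{2t}},\qquad \mathbb P(Y<-t)=\psi(t)=\frac1{1+3e^{2t}}.$$
This defines a distribution with exponential tails, because both functions decrease on $[0,\infty)$ and $\varphi(0)+\psi(0)=\frac34+\frac14=1$.

**Lemma 11.** *Let $Y,Y'$ have this distribution, let $W$ be exponential with mean one, and let all three be independent. Put $X=g(Y,Y')$. Then $W+X$ has the law of $Y$. Moreover, $\mathbb P(Y+Y'>0)=\gamma/2$.*

*Proof.* We have $X>t$ exactly when $\max(Y,Y')>t$ and $\min(Y,Y')<-t$. So for $t>0$,
$$\mathbb P(X>t)=2\varphi(t)\psi(t),\qquad\mathbb P(X>-t)=1-\varphi(t)^2-\psi(t)^2.$$
Direct differentiation gives
$$\varphi'=-\varphi+2\varphi\psi,\qquad\psi'=\psi-\psi^2-\varphi^2.$$
Hence the continuous function $\tau(t)=\mathbb P(Y>t)$ satisfies $\tau(t)+\tau'(t)=\mathbb P(X>t)$ for all $t\ne0$. Integrating gives
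$$\tau(t)=\int_0^\infty e^{-s}\,\mathbb P(X>t-s)\,ds=\mathbb P(W+X>t).$$

For the second statement, note that $\varphi^2=3\psi(1-\psi)$. Therefore
$$\mathbb P(Y+Y'>0)=\varphi(0)^2-2\int_0^\infty\varphi\,\psi'\,dt=\frac9{16}+2\sqrt3\int_0^{1/4}\sqrt{y(1-y)}\,dy.$$
Substituting $y=\sin^2u$ shows that the last integral equals $\pi/24-\sqrt3/32$. The total is $3/8+\pi/(4\sqrt3)=\gamma/2$. ∎

**Lemma 12.** *For each $\alpha>0$ there are an integrable antisymmetric function $\theta$ and a state $x$ on $\mathbb T$ with the following properties. Their values are automorphism-equivariant functions of the weights within some fixed distance $r$, and for every edge $e=uv$,*
$$\mathbb E\,h_\theta(v)\le\frac{3\gamma}4+\alpha,\qquad\mathbb E[W_e\,x_v(e)]=\frac\gamma2,\qquad\mathbb E|x_u(e)-x_v(e)|\le\alpha.$$

*Proof.* We first construct random variables $X_{u\to v}$ and $Y_{u\to v}=W_{uv}+X_{u\to v}$ on the oriented edges such that
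$$X_{u\to v}=g(Y_{u'\to u},Y_{u''\to u}),$$
where $u',u''$ are the other two neighbours of $u$. On a finite subtree with all degrees 1 or 3, give the edges leaving the leaves independent copies of $X$, independent of the weights. Define the remaining variables by the recursion. By Lemma 11 these laws are consistent, so Kolmogorov's theorem gives an automorphism-invariant law on $\mathbb T$.

Under this law, $W_{uv}$, $X_{u\to v}$ and $X_{v\to u}$ are independent. The three variables $Y_{u\to v}$ entering a vertex $v$ are independent copies of $Y$.

For $\sigma\in\Sigma_v$, write $Y(\sigma)=\sum_{vu\in\sigma}Y_{u\to v}$, and let $\sigma_v$ be the almost surely unique maximiser. For $e=uv$ put
$$S_e=W_e+X_{u\to v}+X_{v\to u}.$$
By the definition of $g$,
$$S_e=\max_{\sigma\in\Sigma_v,\ e\in\sigma}Y(\sigma)-\max_{\sigma\in\Sigma_v,\ e\notin\sigma}Y(\sigma). \tag{6}$$
So $e\in\sigma_v$ exactly when $S_e>0$, and the same holds for $\sigma_u$.

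A size-biased exponential variable is the sum of two independent exponential variables. So by Lemma 11,
$$\mathbb E\big[W_e\mathbf 1\{S_e>0\}\big]=\mathbb P(Y+Y'>0)=\gamma/2. \tag{7}$$

Put $\theta^*(v,u)=(X_{u\to v}-X_{v\to u})/2$, so that
$$W_e/2+\theta^*(v,u)=Y_{u\to v}-S_e/2.$$
We claim that $\sigma_v$ attains the maximum in $h_{\theta^*}(v)$. Any other $\sigma\in\Sigma_v$ differs from $\sigma_v$ in exactly two edges $e,e'$. By (6), both $|S_e|$ and $|S_{e'}|$ are at most $Y(\sigma_v)-Y(\sigma)$. The advantage of $\sigma_v$ over $\sigma$ in $h_{\theta^*}(v)$ is therefore
$$Y(\sigma_v)-Y(\sigma)-\tfrac12\big(|S_e|+|S_{e'}|\big)\ge0,$$
as claimed. Exchanging $u$ and $v$ shows that $\mathbb E[\theta^*(v,u)\mathbf 1\{S_e>0\}]=0$. So (7) gives $\mathbb E\,h_{\theta^*}(v)=3\gamma/4$.

Now let $\theta^r(v,u)$ be the conditional expectation of $\theta^*(v,u)$ given the weights within distance $r$ of the edge $uv$. Let $x^r_v\in\Pi_v$ be the conditional expectation of $\mathbf 1_{\sigma_v}$ given the weights within distance $r$ of $v$. As $r\to\infty$, these converge in $L^1$ to the conditional expectations $\theta^\infty$ and $x^\infty$ given all the weights.

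The state $x^\infty$ is consistent, so $\mathbb E|x^r_u(e)-x^r_v(e)|\to0$. By (7), $\mathbb E[W_ex_v^r(e)]=\gamma/2$ for every $r\ge1$. Finally, $h_\theta(v)$ is Lipschitz and convex in $\theta$, so Jensen's inequality gives
$$\lim_{r\to\infty}\mathbb E\,h_{\theta^r}(v)=\mathbb E\,h_{\theta^\infty}(v)\le3\gamma/4.$$
Take $r$ large. ∎

## 6. Proof of Theorem 2

Let $\mu<1$ satisfy $\mu e^{-\mu}=(1+\varepsilon)e^{-(1+\varepsilon)}$, so that $\log(1/\mu)\sim\varepsilon$. Ding, Kim, Lubetzky and Peres [11, Theorem 2] proved that, for $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, every graph property that holds whp in the following model also holds whp for the largest component of $G(n,(1+\varepsilon)/n)$.

1. Let $\Lambda$ be normal with mean $1+\varepsilon-\mu$ and variance $1/(\varepsilon n)$. Take $n$ independent Poisson$(\Lambda)$ variables and keep those that are at least 3, conditioning on their sum being even. Let $\mathcal K$ be a random multigraph with these degrees.
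2. Replace the edges of $\mathcal K$ by paths with independent Geometric$(1-\mu)$ lengths. The result is the 2-core.
3. Attach an independent Poisson$(\mu)$ Galton–Watson tree to each vertex.

Whp $\Lambda\sim2\varepsilon$. So whp $\mathcal K$ has $N\sim\frac43\varepsilon^3n$ vertices, and its vertices of degree greater than 3 have total degree $o(N)$. By the usual first moment bound, it has $o(N)$ cycles of any bounded length.

Given $r$, call a vertex *typical* if its $(r+2)$-ball is isomorphic to that of $\mathbb T$. It follows that whp the atypical vertices have total degree $o(N)$, and $\nu(\mathcal K)=o(N)$.

We realise the path lengths as $\lceil W_e/\log(1/\mu)\rceil$, with independent mean-one exponential weights $W_e$. The rounding changes the length of any subgraph by $O(N)=o(\varepsilon^2n)$.

Given $\mathcal K$, the weak law of large numbers applies to sums over typical vertices of a fixed integrable function of the nearby weights. This is because each weight affects a bounded number of terms.

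### Upper bound

Use $\theta$ from Lemma 12 on the edges at typical vertices, and put $\theta=0$ elsewhere. Every cycle $C$ of $\mathcal K$ satisfies $W(C)\le\sum_vh_\theta(v)$, where at loops and multiple edges we maximise over pairs of half-edges. The atypical vertices contribute $o(N)$ in expectation. So whp every cycle of $\mathcal K$ has weight at most $(3\gamma/4+2\alpha)N$. Hence every cycle in the largest component has length at most $(\gamma+3\alpha)\varepsilon^2n$.

The largest component is whp unique and has $(2+o(1))\varepsilon n$ vertices [10]. Given its vertex set, the rest of the graph is $G(n',p)$ conditioned on a decreasing event, where $p=(1+\varepsilon)/n$ and $n'p\le1-\varepsilon/2$. By Harris's inequality, the rest contains a cycle of length at least $\varepsilon^2n$ with probability at most
$$\sum_{j\ge\varepsilon^2n}\frac{e^{-\varepsilon j/2}}{2j}=o(1).$$
Since $\gamma>1$ and $\alpha$ is arbitrary, the upper bound follows.

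### Lower bound

Fix a small $\beta>0$ and then a large $\lambda$. Delete the loops and multiple edges of $\mathcal K$, and use the weights $w_e=\min(W_e,\lambda)$. Take $x_v$ from Lemma 12 with $\alpha=\lambda^{-2}$ at typical vertices, and $x_v=0$ elsewhere. Since $\mathbb E(W_e-\lambda)_+=e^{-\lambda}$, whp
$$J_\lambda(x)\ge\frac32\Big(\frac\gamma2-e^{-\lambda}-\frac1\lambda-o(1)\Big)N.$$
By Lemma 4 there is a union $H$ of $k$ disjoint paths with
$$w(H)-\lambda k\ge(3\gamma/4-4/\lambda)N.$$
Whp the total weight is at most $2N$, so $k\le3\varepsilon^3n/\lambda$. The corresponding paths in the 2-core cover at least $(\gamma-6/\lambda)\varepsilon^2n$ vertices.

Cut these paths into paths with $t=\lceil\sqrt\lambda/\varepsilon\rceil$ vertices. This loses at most $kt\le4\varepsilon^2n/\sqrt\lambda$ vertices. For large $\lambda$ we can therefore keep
$$m=\lceil(\gamma-\beta)\varepsilon^2n/t\rceil\le2\varepsilon^3n/\sqrt\lambda$$
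disjoint $t$-vertex paths $Q_1,\dots,Q_m$. Their heads and tails are their first and last $\lceil\beta t\rceil$ vertices. Put $h=\lceil\beta m\rceil$. Any $h$ heads, and any $h$ tails, contain at least $\beta^2\varepsilon^2n$ vertices.

Now reveal the attached trees. Each has order $j$ with probability $e^{-\mu j}(\mu j)^{j-1}/j!$. By Stirling's formula this is $\Omega(j^{-3/2})$ for $j\le2\varepsilon^{-2}$. So each tree has at least $\varepsilon^{-2}$ vertices with probability at least $b\varepsilon$, where $b>0$ is an absolute constant.

By Chernoff's bound, the trees attached to $h$ given heads, or to $h$ given tails, contain at least $b\beta^2\varepsilon n/2$ vertices, except with probability at most $\exp(-b\beta^2\varepsilon^3n/8)$. There are at most $2^{m+1}$ choices. So for large $\lambda$, whp this holds for all of them.

The existence of paths $Q_1,\dots,Q_m$ in the 2-core with this property is a graph property. Hence it also holds whp for the largest component of $G(n,(1+\varepsilon)/n)$. Fix such paths there, and add an independent copy of $G(n,\beta\varepsilon/n)$.

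Define a link from $i$ to $j$, with empty support, whenever a new edge joins a tree attached to the tail of $Q_i$ to a tree attached to the head of $Q_j$. Two given disjoint $h$-sets have no link from the first to the second with probability at most $\exp(-b^2\beta^5\varepsilon^3n/4)$. There are at most $4^m$ pairs. So for large $\lambda$, whp Lemma 9 applies.

The resulting directed cycle uses each head and each tail at most once, and the attached trees are disjoint. It therefore gives a cycle in the graph of length at least
$$(m-4h)\big(t-2\lceil\beta t\rceil\big)\ge(1-7\beta)(\gamma-\beta)\varepsilon^2n.$$
The union of the two random graphs can be coupled inside $G(n,(1+(1+\beta)\varepsilon)/n)$. Replacing $\varepsilon$ by $\varepsilon/(1+\beta)$ and letting $\beta\to0$ proves Theorem 2. ∎

## References

1. M. Ajtai, J. Komlós, E. Szemerédi, The longest path in a random graph, *Combinatorica* 1 (1981).
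2. M. Ajtai, J. Komlós, E. Szemerédi, Largest random component of a $k$-cube, *Combinatorica* 2 (1982).
3. D. Aldous, The $\zeta(2)$ limit in the random assignment problem, *Random Structures Algorithms* 18 (2001).
4. M. Anastos, An improved lower bound on the length of the longest cycle in random graphs, arXiv:2208.06851.
5. M. Anastos, A note on long cycles in sparse random graphs, *Electron. J. Combin.* 30 (2023).
6. M. Anastos, Linear-length cycles in the supercritical percolated hypercube, arXiv:2611.05634.
7. M. Anastos, S. Diskin, J. Erde, M. Kang, M. Krivelevich, L. Lichev, Nearly spanning cycle in the percolated hypercube, arXiv:2505.04436.
8. M. Anastos, A. Frieze, A scaling limit for the length of the longest cycle in a sparse random graph, arXiv:1907.03657.
9. I. Ben-Eliezer, M. Krivelevich, B. Sudakov, The size Ramsey number of a directed path, *J. Combin. Theory Ser. B* 102 (2012).
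10. B. Bollobás, *Random Graphs*, 2nd ed., Cambridge University Press, 2001; and T. Łuczak, Component behavior near the critical point of the random graph process, *Random Structures Algorithms* 1 (1990).
11. J. Ding, J. H. Kim, E. Lubetzky, Y. Peres, Anatomy of a young giant component in the random graph, *Random Structures Algorithms* 39 (2011).
12. S. Diskin, M. Kang, M. Krivelevich, I. Markbreit, Combinatorial properties of the giant under supercritical percolation, arXiv:2611.24606.
13. G. Elek, G. Lippner, Borel oracles. An analytical approach to constant-time algorithms, *Proc. Amer. Math. Soc.* 138 (2010).
14. A. Frieze, On large matchings and cycles in sparse random graphs, *Discrete Math.* 59 (1986).
15. G. Kemkes, N. Wormald, An improved upper bound on the length of the longest cycle of a supercritical random graph, arXiv:0907.3511.
16. M. Krivelevich, Percolation on finite graphs, arXiv:2609.28552.
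17. T. Łuczak, Cycles in a random graph near the critical point, *Random Structures Algorithms* 2 (1991).
18. E. Marinari, G. Semerjian, On the number of circuits in random graphs, arXiv:cond-mat/0603657.
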